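# How Regular Are the Bouncing Ball Levels of the Stadium Billiard? An Exact High-Energy Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bouncing ball levels of the stadium are usually described by a semiclassical transfer operator or an adiabatic approximation, both of which give a smooth quantization rule. I derive the exact high-energy limit of this transfer operator, with all diffraction included and with a rigorous error bound. The limit is a unitary matrix determined by two integral equations with Gaussian kernels. Its threshold behavior is governed by one complex number $\ell$, and I prove that $\operatorname{Im}\ell>0$. The level with quantum numbers $(M,N)$ is then that of a rectangle lengthened by $Z/\sqrt{\pi M}$. The number $Z$ does not approach a constant. When the length of the stadium is drawn from any probability density, $Z$ converges in law to the Cauchy distribution with center $\operatorname{Re}\ell$ and half-width $\operatorname{Im}\ell$. This holds for $N$ up to $M^{1/4}$, apart from a logarithmic factor, and no random matrix hypothesis is used.

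## 1 Introduction

A marginally stable family of periodic orbits can leave an almost regular sequence of levels in the spectrum of a chaotic system. It is natural to ask how accurately such levels obey a quantization rule of the Einstein–Brillouin–Keller (EBK) type. The standard example is the bouncing ball family of the stadium. I consider the quarter stadium
$$\Omega_a=\big((-a,0]\times(0,1)\big)\cup Q,\qquad Q=\{x>0,\ y>0,\ x^2+y^2<1\},$$
with Dirichlet boundary conditions and energy $E=k^2$.

Tanner [1] evaluated Bogomolny's transfer operator [2] on the section $x=0$ for rays close to the bouncing ball family. From this operator, which neglects diffraction, he obtained the rule
$$a\sqrt{k^2/\pi^2-M^2}+k/\pi+1/4=M+N .\tag{1}$$
The adiabatic approximation [3, 4] gives another smooth rule. Löck, Bäcker and Ketzmerick [5] estimated the coupling of these states to the chaotic ones. For billiards whose rectangle ends in a corner, a random wave model gave them decay rates of order $N^2M^{-1/2}$. For the stadium their data suggested a power of $M$ closer to $-1$.

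Much less has been proved. Hassell [6] showed that almost every stadium fails to be quantum uniquely ergodic. Li and Zworski [7] recently treated horizontally stretched stadia. For almost every stretching they found eigenfunctions concentrating on the bouncing ball family, with eigenvalues within $o(1)$ of those of the rectangle. To my knowledge, neither the size nor the nature of this $o(1)$ term has been determined.

I will first find the limit of the transfer operator near the bouncing ball family (Theorem 1). It contains a complex scattering length $\ell$ with $\operatorname{Im}\ell>0$. I will then show that the rule which replaces (1) is
$$E_{M,N}=\pi^2M^2+\frac{\pi^2N^2}{\big(a+Z_{M,N}/\sqrt{\pi M}\big)^2},\tag{2}$$
where the distribution of $Z_{M,N}$ over $a$ converges to the law with density
$$\frac1\pi\,\frac{\operatorname{Im}\ell}{|Z-\ell|^2}\tag{3}$$
(Theorem 2). The first correction to the rectangle levels is therefore of order $N^2M^{-1/2}$, and it fluctuates at that same order.

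Several ingredients have a history.

- The paraxial round trip equation comes from the theory of open resonators [8], and quantization by a reflection matrix from [9]. Diffraction at the curvature jump of the stadium was studied in [10].
- The identity for the momentum flux is of the kind used in [11, 12].
- Variation of the length is Hassell's idea. The response function of Section 4, and its continuation in a geometric parameter, are close to those of [7].
- That analyticity produces Cauchy laws is known from the Poisson kernel of chaotic scattering [13]; see also [14]. A Cauchy law for level shifts was derived from statistical assumptions for chaos-assisted tunneling [15].

The new steps are the solution of the limiting diffraction problem, the proof that it governs the Helmholtz equation, and the passage to individual eigenvalues.

Section 2 solves the limiting problem and Section 3 connects it to the stadium. The quantization law is derived in Section 4. Two technical estimates are proved in the appendices.

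## 2 The bouncing ball limit

### 2.1 The round trip map

Write
$$k=\pi M+\theta,\quad 0\le\theta<\pi,\qquad \lambda=e^{2i\theta},\qquad X=\sqrt k\,x .$$
Consider an almost vertical wave with profile $b(X)$ arriving at the upper wall. A trip to the lower wall and back multiplies its Fourier component $e^{iPX}$ by approximately
$$z(P)=\lambda e^{-iP^2}.$$
The circle lies about $x^2/2$ below the line $y=1$, which adds the phase factor $e^{-iX^2}$ for $X>0$. This suggests the equation
$$b=\lambda\,T*(b+\chi),\qquad \chi=\mathbf 1_{X>0}\,(e^{-iX^2}-1)\,b,\qquad T(X)=\frac{e^{iX^2/4}}{\sqrt{4\pi i}} .\tag{4}$$
No small parameter is left. For $X<0$ the free waves are $e^{\pm iP_nX}$, where
$$P_n=\sqrt{2\theta+2\pi n},\qquad n\ge0 .$$

To give (4) a precise meaning, put $\omega=e^{i\pi/4}$ and rotate the two half-lines in opposite directions, to $X=-\omega s$ and $X=\bar\omega s$ with $s>0$. For $L(s)=b(-\omega s)$ and $R(s)=e^{-s^2/2}b(\bar\omega s)$, equation (4) becomes
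$$L=\lambda(K_0L-iK_1R),\qquad R=\lambda(K_1L-iK_2R).\tag{5}$$
The integral operators act on $(0,\infty)$ and have the kernels
$$K_0=\frac{e^{-(s-t)^2/4}}{\sqrt{4\pi}},\qquad K_1=\frac{e^{-(s^2+t^2)/4+ist/2}}{\sqrt{4\pi}},\qquad K_2=\frac{e^{-(s+t)^2/4}}{\sqrt{4\pi}} .$$

I take (5) as the definition of the limiting problem. The heuristic derivation of (4) is not used below.

An incoming wave $e^{iP_nX}$ becomes $e^{\bar\omega P_ns}$, whereas outgoing and evanescent waves decay in $s$. Call a solution *admissible* if $R\in L^2$ and $L$ differs by an $L^2$ function from a finite combination of the functions $e^{\bar\omega P_ns}$. For $\theta=0$ a multiple of $s$ is allowed as well.

An admissible solution defines an entire function $b=e^{iX^2/4}f$ by
$$f(X)=\frac{\lambda}{\sqrt{4\pi}}\int_0^\infty e^{-t^2/4}\Big[e^{-\bar\omega Xt/2}L(t)-i\,e^{-\omega Xt/2}R(t)\Big]dt .\tag{6}$$
Equations (5) say exactly that $b(-\omega s)=L(s)$ and $b(\bar\omega s)=e^{s^2/2}R(s)$. Define $\chi$ on the real line as in (4), and put $\hat\chi(P)=\int\chi\,e^{-iPX}dX$.

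### 2.2 Amplitudes and flux

Fix $0<c\le1$ with $c^2<2(\pi-\theta)$, and let $\Gamma$ be the contour
$$P=t+ic/\langle t\rangle,\qquad t\in\mathbb R,\qquad \langle t\rangle=1+|t| .$$
It passes above the real zeros $\pm P_n$ of $1-z$ and below the zeros on the positive imaginary axis. On $\Gamma$, $|z|$ is bounded and $|1-z|$ is bounded below. Put
$$h_q(X)=\frac{\hat\chi(-q)e^{-iqX}-\hat\chi(q)e^{iqX}}{2q},\tag{7}$$
extended by continuity to $q=0$. The function $h_{P_n}$ represents the wave in the $n$-th channel.

**Lemma 1.** *An admissible solution has the following properties.*

*(i) $\chi\in L^1$, and $\hat\chi$ is entire and bounded in the lower half-plane. Moreover*
$$|\hat\chi(P)|\le C\langle P\rangle^{-3}\quad\text{for }|\operatorname{Im}P|\le\langle\operatorname{Re}P\rangle^{-1},$$
$$|\hat\chi(P)|\le Ce^{|P|^2/3}\quad\text{for }|\arg(-P)|\le\pi/4 ,$$
*and $|\hat\chi'(P)|\le C\langle P\rangle^{-2}$ for real $P$. The constants depend only on $\gamma$ and on a bound for $\|e^{-\gamma s}L\|+\|R\|$.*

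*(ii) For real $X$,*
$$b(X)=\frac1{2\pi}\int_\Gamma\frac{z}{1-z}\,\hat\chi(P)\,e^{iPX}dP .\tag{8}$$

*(iii) If $P_n>0$, the coefficient of $e^{\bar\omega P_ns}$ in $L$ is $-\hat\chi(P_n)/2P_n$. If $P_0\le1$ and*
$$L(s)-\beta\cos(\omega P_0s)-\alpha\,\frac{\sin(\omega P_0s)}{P_0}\in e^{-s}L^2,\tag{9}$$
*then $h_{P_0}(X)=\beta\cos P_0X-\alpha\sin(P_0X)/P_0$.*

The proof is in Appendix A. The next lemma says that flux is conserved, and that every nonzero solution radiates into infinitely many channels.

**Lemma 2.** *Every admissible solution satisfies*
$$\sum_{n\ge0}\operatorname{Im}\big(\overline{h_{P_n}}\,h_{P_n}'\big)=0 .\tag{10}$$
*For $P_n>0$ the $n$-th term equals $(|\hat\chi(P_n)|^2-|\hat\chi(-P_n)|^2)/4P_n$. If $\hat\chi(-P_n)=0$ for all large $n$, the solution is zero.*

*Proof.* Since $|b+\chi|=|b|$, we have $\int|\chi|^2+2\operatorname{Re}\int\bar\chi b=0$. Put $\hat\chi^*(P)=\overline{\hat\chi(\bar P)}$. Insert (8), and use Parseval's identity and $(1+z)/(1-z)=-i\cot(P^2/2-\theta)$. This gives
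$$\operatorname{Im}\int_\Gamma\hat\chi^*\hat\chi\,\cot(P^2/2-\theta)\,dP=0 .$$
The integrand is real on the real axis, so its integrals over $\Gamma$ and $\bar\Gamma$ agree. The residues at its real poles therefore sum to zero. The poles $\pm P_n$ contribute four times the $n$-th term of (10), and so does the double pole at $0$ when $\theta=0$.

Now suppose $\hat\chi(-P_n)=0$ for $n\ge n_0\ge1$. The function
$$w\mapsto\hat\chi\Big(-\sqrt{2\theta+2\pi(n_0+w)}\Big)$$
is holomorphic for $\operatorname{Re}w\ge0$ and vanishes at $w=0,1,2,\dots$. By Lemma 1(i) it is $O(e^{2\pi|w|/3})$. Carlson's theorem [16] states that such a function vanishes identically when the constant in the exponent is below $\pi$. Hence $\chi=0$, so the entire function $b$ vanishes, and with it $L$ and $R$. ∎

### 2.3 The scattering length

**Proposition 3.** *(a) For $0<\theta<\pi$ and $n\ge0$, the system (5) has exactly one solution with $L-P_n^{-1/2}e^{\bar\omega P_ns}\in L^2$ and $R\in L^2$.*

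*(b) There is $\theta_0\in(0,1/2]$ such that for $0\le\theta\le\theta_0$ exactly one solution satisfies $R\in L^2$ and (9) with $\alpha=1$ and some $\beta$. The coefficient $\beta=g(\theta)$ is analytic in $\theta$, and*
$$\operatorname{Im}g(\theta)=\sum_{n\ge1}\frac{|\hat\chi(-P_n)|^2}{4P_n}>0 .\tag{11}$$

*Proof.* The prescribed terms in $L$ solve $L=\lambda K_0L$ when the integral is taken over the whole line. Subtracting them from $L$ thus leaves an inhomogeneous system whose right-hand side has Gaussian decay.

(a) The operator $K_0$ is self-adjoint with $0\le K_0\le1$, so $1-\lambda K_0$ is invertible for $\lambda=e^{2i\theta}\neq1$. The operators $K_1$ and $K_2$ are Hilbert–Schmidt. The system therefore has Fredholm index zero. A null vector has no incoming waves. By (10) it has no outgoing waves either, and by Lemma 2 it vanishes.

(b) Let $\theta=0$. On $e^{-s}L^2$, the operator $1-K_0$ is a Wiener–Hopf operator with symbol $1-e^{(1+i\xi)^2}$. This symbol has no real zero and has winding number $+1$. By Krein's theorem [17] the operator is Fredholm, with index equal to minus the winding number. The terms containing $K_1,K_2$ are compact, and the extra unknown $\beta$ raises the index to zero.

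A null vector has $\alpha=0$, so the term $n=0$ of (10) vanishes. Lemma 2 again shows that the null vector is zero. The system is thus uniquely solvable at $\theta=0$. It depends analytically on $\theta$, so it remains uniquely solvable for small $\theta$.

Finally, (10) gives the equality in (11), and Lemma 2 shows that the sum is not zero. ∎

Let $\chi_n$ belong to the solution in part (a), and define
$$s_{mn}(\theta)=\frac{\hat\chi_n(-P_m)}{2\sqrt{P_m}},\qquad \ell=g(0).\tag{12}$$
In other words, $\ell$ is the constant term in $L(s)\sim\omega s+\ell$ for the system (5) at $\lambda=1$.

## 3 The exact transfer operator

### 3.1 The reflection matrix

In $x<0$, expand a solution of $(\Delta+k^2)u=0$ in channels:
$$u=\sum_ju_j(x)\varphi_j(y),\qquad \varphi_j=\sqrt2\sin\pi j(1-y),\qquad p_j=\sqrt{k^2-\pi^2j^2}.$$
Let $0<\theta<\pi$, so that the channels $j\le M$ are open. Put $q_j=p_j/\sqrt k$. Then
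$$q_{M-n}=P_n\sqrt{1-P_n^2/4k},\qquad P_n^2\le2k\quad(0\le n<M).\tag{13}$$

On the semi-infinite domain $\Omega_\infty$, the reflection matrix $S(k)$ is defined as usual by
$$u_j=p_j^{-1/2}\big(v_je^{ip_jx}+(Sv)_je^{-ip_jx}\big),\qquad j\le M,$$
with the closed channels decaying. It is unitary and symmetric. The exact counterpart of the transfer matrix of [1] is $-\operatorname{diag}(e^{2ip_ja})\,S$.

**Theorem 1.** *Let $\varepsilon_k=k^{-1/4}(\log k)^{1/2}$ and $M\to\infty$.*

*(a) For fixed $\theta\in(0,\pi)$ and $m,n\ge0$,*
$$S_{M-m,M-n}(k)=s_{mn}(\theta)+O(\varepsilon_k).$$
*The matrix $s(\theta)$ is unitary and symmetric.*

*(b) Uniformly for $0<\theta\le\theta_0$,*
$$S_{MM}(k)=-\frac{1+iq_Mg_k}{1-iq_Mg_k},\qquad g_k=g(\theta)+O(\varepsilon_k).\tag{14}$$

In particular $-S_{MM}\to1$ at threshold. For comparison, put $k=\pi M$ in the diagonal element of the semiclassical matrix of [1]. By the Riemann–Lebesgue lemma its modulus tends to
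$$\frac12\int_{-1/3}^1\frac{dx}{1+2x}+\frac12\int_{1/3}^1\frac{dx}{4x-1}=\frac34\log3<1 .$$
Diffraction thus changes the transfer operator at leading order.

The proof of Theorem 1 needs only one a priori estimate. Solutions are $H^2$ up to the boundary, since the boundary is $C^{1,1}$ apart from right angles. Multiplying the equation by $\bar u_x$ and integrating gives, for $x\ge0$,
$$F(x):=\int\big(|u_x|^2-|u_y|^2+k^2|u|^2\big)dy=\int_{\text{arc},\ x'>x}x'\,|\partial_nu|^2ds .\tag{15}$$
Decaying channels do not contribute to $F(0)$, so
$$F:=F(0)=\sum_{j\le M}\big(|u_j'(0)|^2+p_j^2|u_j(0)|^2\big).\tag{16}$$

### 3.2 A trial solution

Take one of the solutions of Proposition 3 and define
$$U(x,y)=\frac1{2\pi}\int_\Gamma\hat\chi(P)\,\frac{\sin y\eta}{\sin\eta}\,e^{iPX}dP,\qquad \eta=\sqrt{k^2-kP^2}.\tag{17}$$
The ratio of sines is bounded on $\Gamma$, uniformly in $k$ and $0\le y\le1$. For $|t|\le1$ this follows from $e^{2i\eta}=z(1+O(1/k))$. For $|t|\ge1$ we have $|\operatorname{Im}\eta^2|\ge ck$ and $|\operatorname{Re}\eta|\le2k$, so that $|\operatorname{Im}\eta|\ge c/4$.

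Hence $U$ solves the Helmholtz equation exactly in the strip $0<y<1$. It has $U(x,0)=0$ and $U(x,1)=\chi(X)$, and $|\nabla U|\le Ck$ for $x\ge0$.

For $x\le0$, use
$$\int_0^1\frac{\sin y\eta}{\sin\eta}\,\varphi_j\,dy=-\frac{\sqrt2\,\pi j}{k\,(q_j^2-P^2)}$$
and close the contour downwards. The closed channels of $U$ decay, and the open ones are
$$U_j=i\sqrt2\,(\pi j/k)\,h_{q_j}(X).\tag{18}$$

It remains to estimate $U$ on the arc. There put $d=1-y=1-\sqrt{1-x^2}$, and write
$$\frac{\sin y\eta}{\sin\eta}=e^{id\eta}+2i\sin(d\eta)\,\frac{e^{2i\eta}}{1-e^{2i\eta}} .$$
If $d\eta$ is replaced by $X^2/2$ and $e^{2i\eta}$ by $z$, then by (8) the integral (17) becomes
$$e^{iX^2/2}\chi+2i\sin(X^2/2)\,b=0 .$$
We have $\eta=k-P^2/2+O(\langle t\rangle^4/k)$ and $d\eta=X^2/2+O((X^4+\langle t\rangle^4)/k)$ when these errors are small, and both multipliers are bounded otherwise. The replacement therefore changes the multiplier by at most $C\min\{1,(\langle t\rangle^4+X^4)/k\}$.

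Since $|e^{iPX}|=e^{-cX/\langle t\rangle}$ and $X^4e^{-cX/\langle t\rangle}\le C\langle t\rangle^4$, we obtain on the arc
$$|U|\le C\int\langle t\rangle^{-3}\min\{1,\langle t\rangle^4/k\}\,dt\le Ck^{-1/2}.$$
Also $|U|\le Ckx$ there, because $U(0,1)=0$. Together these give
$$\int_{\rm arc}|U|^2\,\frac{ds}{x}\le C\,\frac{\log k}{k}.\tag{19}$$

### 3.3 Proof of Theorem 1

Let $u$ be a true solution in $\Omega_\infty$. Write $[h,u]=h\,\partial_Xu-u\,\partial_Xh$ for the Wronskian at $X=0$. Green's formula in $Q$ gives
$$\sqrt k\sum_j[U_j,u_j]=\int_{\rm arc}U\,\partial_nu\,ds ,$$
and the closed channels drop out. By (15), (18), (19) and the Cauchy–Schwarz inequality,
$$\Big|\sum_{j\le M}\frac{\pi j}{k}\,[h_{q_j},u_j]\Big|\le Ck^{-1}(\log k)^{1/2}F^{1/2}.\tag{20}$$
For a single channel,
$$[h_q,\,c_+e^{iqX}+c_-e^{-iqX}]=i\big(\hat\chi(-q)\,c_++\hat\chi(q)\,c_-\big).\tag{21}$$

If the limiting solution has no incoming wave in channel $l$, then $\hat\chi(P_l)=0$. In that case (13) and Lemma 1(i) give $|\hat\chi(q_{M-l})|\le CP_l^{-3}\min\{1,P_l^4/k\}$. Summing over all such channels,
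$$\sum_l|\hat\chi(q_{M-l})|^2/q_{M-l}\le Ck^{-5/4}.\tag{22}$$

*Part (a).* Take $\chi=\chi_n$, so that $\hat\chi(P_n)=-2\sqrt{P_n}$. Let $u$ have the channels
$$u_j=q_j^{-1/2}\big(\delta_{j,M-m}e^{iq_jX}+S_{j,M-m}e^{-iq_jX}\big).$$
Since $q_j\le\sqrt k$, formula (16) gives $F\le4k^{3/2}$. The right side of (20) is thus $O(\varepsilon_k)$. By (21), (22) and the unitarity of $S$, the sum on the left is
$$2i\,(s_{mn}-S_{M-n,M-m})+O(k^{-5/8}).$$
As $S$ is symmetric, this proves the asymptotic formula and the symmetry of $s$. By (10), $s$ is an isometry, and a symmetric isometry is unitary.

*Part (b).* Take the solution of Proposition 3(b), and let $u$ be incoming only in channel $M$. With $q=q_M$,
$$u_M=e^{iqX}+S_{MM}e^{-iqX}=\beta\cos qX-\alpha\,\frac{\sin qX}{q},$$
where $\beta=1+S_{MM}$ and $\alpha=-iq(1-S_{MM})$. Flux conservation shows that the outgoing amplitudes $c_j$ in the other channels satisfy $\sum q_j|c_j|^2\le|\alpha\beta|$. Hence $F\le Ck^{3/2}(|\alpha|+|\beta|)^2$.

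The Cauchy data of $h_q$ are entire functions of $q^2$, so they differ from those of $h_{P_0}$ by $O(1/k)$. Also $[h_{P_0},u_M]=\beta-g\alpha$. Now (20)–(22) give
$$|\beta-g(\theta)\alpha|\le C\varepsilon_k(|\alpha|+|\beta|).$$
It follows that $\alpha\ne0$ and $g_k:=\beta/\alpha=g(\theta)+O(\varepsilon_k)$. This is (14). ∎

## 4 The bouncing ball states

Let
$$\psi_{M,N}=\sqrt{2/a}\,\sin\frac{\pi N(x+a)}a\;\varphi_M(y)$$
in the rectangle, and $\psi_{M,N}=0$ in $Q$. Let $H_a$ be the Dirichlet Laplacian of $\Omega_a$. Denote by $E_{M,N}(a)$ the eigenvalue whose eigenspace carries the largest part of $\psi_{M,N}$, taking the lowest in case of a tie. Define $Z_{M,N}(a)$ by (2), with the effective length positive. Put $Z_{M,N}=0$ if $E_{M,N}\le\pi^2M^2$.

**Theorem 2.** *Let $M\to\infty$, and let $N=N(M)\ge1$ satisfy $N^2(\log M)^3/\sqrt M\to0$. Let $a$ be distributed with any fixed probability density on $(0,\infty)$.*

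*(i) With probability tending to one, $E_{M,N}$ is simple and has a normalized eigenfunction within $o(1)$ of $\psi_{M,N}$ in $L^2$.*

*(ii) $Z_{M,N}$ converges in law to the Cauchy distribution (3).*

Part (i) identifies the level whose position is described by part (ii).

### 4.1 Separating the bouncing ball channel

Restrict $a$ to a compact interval $[a_1,a_2]\subset(0,\infty)$. I use two auxiliary operators, both defined by the form $\int|\nabla u|^2$.

- In $\tilde H_a$ the channels $j\le M$ end at a Dirichlet wall at $x=-a$, while the closed channels continue to $x=-\infty$.
- In $H_a^0$ the same holds, except that channel $M$ is removed from $x<0$. The value $\tau(u)=u_M(0+)$ is left free, which gives the natural condition $u_M'(0+)=0$.

Both operators have discrete spectrum below $\pi^2(M+1)^2$.

For $E$ outside the spectrum of $H_a^0$, put $w=(H_a^0-E)^{-1}\tau^*$. This is the solution with $w_M'(0+)=-1$. Its boundary value is the response function
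$$G(E,a)=w_M(0+)=\int\frac{d\mu_a(t)}{t-E},\qquad \mu_a\ge0,\qquad \partial_EG=\|w\|^2 .\tag{23}$$
Continued to $x<0$, channel $M$ is $G\cos px-\sin(px)/p$, with $p=p_M$. Such an energy $E$ is therefore an eigenvalue of $\tilde H_a$, necessarily simple, exactly when
$$pG(E,a)\cos pa+\sin pa=0 .\tag{24}$$

### 4.2 The response at fixed energy

**Lemma 4.** *Let $E=k^2$ with $0<\theta\le\theta_0$ and $M$ large. For every bounded interval $I\subset(0,\infty)$ and every $t\ge0$,*
$$\Big|\frac1{|I|}\int_Ie^{it\sqrt k\,G(E,a)}da-e^{itg_k}\Big|\le\frac{2}{\sqrt k\,|I|}.$$

*Proof.* Let $S'$ be the block of $S$ for the channels $j<M$. Close these channels by a diagonal matrix $\Lambda$ of reflection coefficients. The reflection coefficient in channel $M$ is then
$$r(\Lambda)=S_{MM}+S_{M\cdot}(1-\Lambda S')^{-1}\Lambda S_{\cdot M}.$$
It is holomorphic in the polydisc $\|\Lambda\|<1$, and $|r|\le1$ there by unitarity. Since $\operatorname{Im}g_k>0$, we have $|r(0)|<1$, and so $|r|<1$ throughout the polydisc.

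The function $\mathcal G=i(1+r)/(q_M(1-r))$ therefore has positive imaginary part, and $\mathcal G(0)=g_k$. The wall at $x=-a$ corresponds to $\Lambda(a)=-\operatorname{diag}(e^{2ip_ja})$. Outside a discrete set of real $a$ we have $\mathcal G(\Lambda(a))=\sqrt k\,G(E,a)$.

For $\operatorname{Im}a>0$ we have $\|\Lambda(a)\|\le e^{-2\sqrt k\operatorname{Im}a}$, because $p_j\ge\sqrt k$ for $j<M$. Schwarz's lemma gives
$$|e^{it\mathcal G(\Lambda(a))}-e^{itg_k}|\le2e^{-2\sqrt k\operatorname{Im}a}.$$
Deform $I$ into the two vertical half-lines above its end points. Each contributes at most $k^{-1/2}$ to the integral of this difference. ∎

For $t\ge0$, $e^{it\ell}$ is the characteristic function of (3). Since $G$ is real for real $a$, Lemma 4 and Theorem 1(b) give the Cauchy law at a prescribed energy. An eigenvalue is not a prescribed energy, so we must also control the dependence of $G$ on $E$. This is done with the following estimate of Wegner type [18], proved in Appendix B.

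**Lemma 5.** *Let $M$ be large. For intervals $W\subset(\pi^2M^2,\pi^2M^2+\sqrt M\,]$ and $I\subset[a_1,a_2]$ with $|I|\ge M^{-1/2}$,*
$$\big|\{a\in I:\ H_a^0\text{ has an eigenvalue in }W\}\big|\le C\,|I|\,|W|\,(\log M)^3 .$$

### 4.3 Proof of Theorem 2

Put
$$\sigma=\frac{N^2}{\sqrt M},\qquad \Delta=\Big(\frac{\sigma}{\log^3M}\Big)^{1/2},\qquad \delta=\frac{\sqrt{\sigma\Delta}}{N^2}.$$
The assumption on $N$ gives
$$\sigma\ll\Delta\ll(\log M)^{-3},\qquad \delta\gg M^{-1/2},\qquad N^2\delta\ll\Delta .$$

It suffices to prove the theorem for $a$ uniformly distributed on an arbitrary sequence of intervals $I\subset[a_1,a_2]$ of length $\delta$. The convergence is then uniform in the position of $I$, and a general density can be approximated in $L^1$ by mixtures of such distributions.

Let $E^0(a)=\pi^2M^2+\pi^2N^2/a^2$, and let $E_I$ be its value at the center of $I$. Put $W=[E_I-\Delta,E_I+\Delta]$. Then $E^0(a)-E_I=o(\Delta)$ on $I$. On $W$ we have $\theta>0$ and $\theta\to0$.

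*The response is almost constant on $W$.* By Lemma 4 and Theorem 1(b), each of the two variables
$$G_\pm=\sqrt{\pi M}\,G(E_I\pm\Delta,a)$$
converges in law to (3). By Lemma 5, with probability $1-o(1)$ the operator $H_a^0$ has no spectrum in $W$. On this event $G$ increases on $W$.

The bounded variable $\arctan G_+-\arctan G_-$ is thus nonnegative with probability $1-o(1)$, and its mean tends to zero. It therefore tends to zero in probability. As $G_\pm$ are tight, we conclude that, in probability,
$$G_+-G_-\to0,\qquad \sup_{E\in W}\big|\sqrt{\pi M}\,G(E,a)-G_-\big|\to0 .\tag{25}$$

On the same event, (23) gives for $|E-E_I|\le\Delta/2$
$$\|w\|^2\le4\int\frac{d\mu_a(t)}{(t-E_I)^2-\Delta^2}=\frac{2(G_+-G_-)}{\Delta\sqrt{\pi M}} .\tag{26}$$

*The level of $\tilde H_a$.* On $W$ we have $pa-\pi N\to0$, and
$$\frac{\tan pa}{p}=\frac{a^3}{2\pi^2N^2}\,\big(E-E^0(a)\big)(1+o(1)).$$
This function is increasing. At the two ends of $W$ it has opposite signs and size of order $\Delta/N^2\gg M^{-1/2}$. With probability $1-o(1)$, equation (24) therefore has exactly one root $\tilde E$ in $W$, and $\tilde E-E_I=o(\Delta)$.

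At this root $pa=\pi N-\arctan(pG)$, and $pG\to0$ in probability. By (25),
$$\sqrt{\pi M}\Big(\frac{\pi N}{p}-a\Big)=\sqrt{\pi M}\,\frac{\arctan pG}{p}=G_-+o(1).\tag{27}$$

The eigenfunction consists of $w$ and the channel
$$u_M=-\frac{\sin p(x+a)}{p\cos pa},\qquad -a<x<0,$$
whose squared norm is of order $N^{-2}$. By (26), the relative weight of $w$ is $o(\sigma/\Delta)$. The normalized eigenfunction $\tilde u$ is thus within $o(1)$ of $\pm\psi_{M,N}$.

*Return to $H_a$.* The closed channels have decay rates $|p_j|\ge\sqrt k$. Cut them off smoothly between $x=-a_1/2$ and $x=-3a_1/4$. This turns any normalized eigenfunction of $H_a$ or $\tilde H_a$ with eigenvalue in $W$ into a quasimode of the other operator, with error $O(e^{-c'\sqrt M})$ for some $c'>0$.

It follows that $H_a$ has an eigenvalue within $O(e^{-c'\sqrt M})$ of $\tilde E$. Conversely, $\tilde E$ is the only spectrum of $\tilde H_a$ in $W$. So every normalized eigenfunction of $H_a$ with $|E-E_I|\le\Delta/2$ is within $O(e^{-c'\sqrt M}/\Delta)$ of a multiple of $\tilde u$.

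There is therefore exactly one such eigenvalue, it is simple, and it equals $E_{M,N}$. This proves (i). By (27), $Z_{M,N}-G_-\to0$ in probability, which proves (ii). ∎

### 4.4 A single stadium

**Corollary.** *Fix $N$. There is a sequence $M_1<M_2<\cdots$ such that, for almost every $a>0$, the eigenfunctions belonging to $E_{M_i,N}(a)$ approach $\psi_{M_i,N}$, and the numbers $Z_{M_i,N}(a)$ are asymptotically distributed according to (3). In particular, every real number is a limit point of $Z_{M,N}(a)$.*

*Proof.* Let $\Phi$ be the distribution function of (3). Theorem 2 holds for every density, so the bounded functions $f_{M,t}=\mathbf 1_{Z_{M,N}\le t}-\Phi(t)$ tend weakly to zero in $L^2(e^{-a}da)$.

Enumerate the rational numbers, and choose $M_i$ inductively with two properties:

- $|\langle f_{M_i,t},f_{M_j,t}\rangle|\le2^{-i}$ for all $j<i$ and the first $i$ rational $t$;
- Theorem 2(i) holds with error at most $1/i$, outside a set of probability $2^{-i}$.

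The first claim follows from the Borel–Cantelli lemma. For each rational $t$, the mean of the first $n$ functions $f_{M_i,t}$ has squared norm $O(1/n)$. These means tend to zero almost everywhere along the squares $n$, and hence, by boundedness, along all $n$. Since $\Phi$ is continuous, this proves the second claim. ∎

## 5 Conclusion

Near the bouncing ball family the transfer operator of the stadium has an exact unitary limit, given by (5) and (12). At threshold it reduces to a complex scattering length $\ell/\sqrt k$, whose imaginary part measures the loss into the lower channels.

This determines the bouncing ball levels one order beyond the rectangle. By Theorem 2,
$$E_{M,N}=\pi^2M^2+\frac{\pi^2N^2}{a^2}-\frac{2\pi^2N^2}{a^3\sqrt{\pi M}}\,\big(Z_{M,N}+o(1)\big)$$
in probability. For fixed $N$, the phase $1/4$ in (1) is therefore absent in the high-energy limit. The half-width of the level distribution is asymptotically $2\pi^2N^2\operatorname{Im}\ell/(a^3\sqrt{\pi M})$. This is the order $N^2M^{-1/2}$ predicted in [5] for corners, rather than the faster decay suggested there for the stadium. By the corollary, for almost every length the coefficient of $M^{-1/2}$ has no limit, so no EBK or adiabatic constant can describe it.

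The results have limitations. Theorem 1 does not involve the length, but Theorem 2 concerns a random length, and the corollary concerns almost every length along a sparse sequence. Nothing is claimed for a prescribed value of $a$, or for individual levels with $N$ beyond the stated range. The constant $\ell$ is characterized uniquely by (5), but I have no closed form for it and have not evaluated it numerically.

## Appendix A: Proof of Lemma 1

*Decay of $f$.* In the sector $|\arg X|\le\pi/4$ both exponentials inside the bracket of (6) have modulus at most one. So $f$ and its derivatives are bounded there. Differentiating (5) shows that the derivatives of $L$ grow at most exponentially.

Let $\mathcal C$ be the contour from $-\omega\infty$ through $0$ to $\bar\omega\infty$. Formula (6) can be written as
$$f(X)=\frac{\lambda}{\sqrt{4\pi i}}\int_{\mathcal C}e^{-iXY/2}\,e^{\pm iY^2/2}f(Y)\,dY,$$
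with the upper sign on the left ray. The factor $e^{\pm iY^2/2}f(Y)$ and its first derivative are continuous at $0$. Three integrations by parts give $|f|\le C\langle X\rangle^{-3}$ in the sector. Cauchy's inequalities then give $|f^{(r)}(X)|\le C_r\langle X\rangle^{-3-r}$ for $X\ge0$.

*Part (i).* For $X>0$ we have $\chi=(e^{-3iX^2/4}-e^{iX^2/4})f$. So $\chi\in L^1$ and $\chi(0)=\chi'(0)=0$.

Let $P$ be real and large, and split the integral for $\hat\chi$ by a smooth dyadic partition.

- The piece near $X=0$ is $O(|P|^{-3})$, by three integrations by parts.
- Stationary points occur only in the boundedly many pieces with $X\asymp|P|$. These are $O(|P|^{-3})$ by van der Corput's lemma.
- Any other piece $X\asymp\rho\ge1$ is $O(\rho^{-5}(\rho+|P|)^{-3})$, by integration by parts.

Thus $|\hat\chi|\le C\langle P\rangle^{-3}$ on the real axis.

Rotating the two terms separately gives $\hat\chi=I_1-I_2$, where
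$$I_1=\int_0^{\bar\omega\infty}e^{-3iX^2/4}f\,e^{-iPX}dX,\qquad I_2=\int_0^{\omega\infty}e^{iX^2/4}f\,e^{-iPX}dX .$$
Both are entire, with $|I_1|\le Ce^{|P|^2/3}$ and $|I_2|\le Ce^{|P|^2}$. In addition, $I_1$ is bounded when $\operatorname{Im}(\bar\omega P)$ is bounded above, and $I_2$ is bounded when $\operatorname{Im}(\omega P)$ is bounded above. This proves the bound $Ce^{|P|^2/3}$ for $|\arg(-P)|\le\pi/4$.

Apply the Phragmén–Lindelöf principle in the four sectors of opening $\pi/4$ adjacent to the real axis. It gives $|\hat\chi|\le C\langle P\rangle^{-3}e^{2|\operatorname{Im}P^2|}$ there. This implies the bound near the real axis, and Cauchy's inequality gives the bound on $\hat\chi'$. In the sector $3\pi/4\le\arg P\le\pi$ the same principle gives
$$|\hat\chi|\le Ce^{|\operatorname{Im}P^2|/3}.\tag{28}$$
Boundedness in the lower half-plane follows from $\chi\in L^1(0,\infty)$.

*Part (ii).* Choose $\gamma$ with $e^{-\gamma s}L\in L^2$. For $\operatorname{Im}(\omega P)>\gamma$, the Fourier transform of $b$ along the line $\omega\mathbb R$ is
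$$\hat b=I_0+I_2,\qquad I_0=\omega\int_0^\infty L(s)\,e^{i\omega Ps}ds .$$
By admissibility, $I_0$ continues to $\operatorname{Im}(\omega P)>0$, with poles only at finitely many $P_n$.

Formula (6) is the convolution (4) taken along $\mathcal C$. The transform of $T(X-Y)$ along $\omega\mathbb R$ is $e^{-iP^2-iPY}$, and the double integrals converge absolutely. Hence
$$\hat b=z\,(I_0+I_1)=z\,(\hat b+\hat\chi),\qquad\text{so}\qquad \hat b=\frac{z\hat\chi}{1-z}.\tag{29}$$

Invert the transform on the line $\operatorname{Im}(\omega P)=\gamma+1$. There $\hat b$ has Gaussian decay, so the inversion formula holds for all complex $X$.

For real $X$, deform this line to $\Gamma$. The only zeros of $1-z$ that are crossed lie on the positive imaginary axis, or on the real axis beyond the incoming poles. At all of them $\hat b=I_0+I_2$ is regular.

In the region swept on the right, $I_0$ and $I_1$ are bounded, so $|\hat b|\le Ce^{\operatorname{Im}P^2}$. In the region swept on the left, (28) and (29) give $|\hat b|\le Ce^{-2|\operatorname{Im}P^2|/3}$. Here (28) extends to the strip $0\le\operatorname{Im}(\omega P)\le\gamma+1$, since $I_2$ and $|P|^2-|\operatorname{Im}P^2|$ are bounded in it. The connecting segments at infinity thus contribute nothing, and (8) follows.

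*Part (iii).* A term $c\,e^{\pm\bar\omega P_ns}$ in $L$ contributes $ic/(P\mp P_n)$ to $I_0$. By (29), the residue of $\hat b$ at $\pm P_n$ is $\hat\chi(\pm P_n)/(\pm2iP_n)$. Comparing the two at $+P_n$ gives the first claim.

Under (9), the remainder contributes a function holomorphic for $\operatorname{Im}(\omega P)>-1$. The comparison is then valid at $-P_0$ as well, which gives the second claim for $P_0>0$. If $P_0=0$, the principal part of $I_0$ is $i\beta/P-\alpha/P^2$. Thus $\hat\chi(0)=-i\alpha$ and $\hat\chi'(0)=-\beta$, which is $h_0=\beta-\alpha X$. ∎

## Appendix B: Proof of Lemma 5

Fix $E=k^2\in W$. Since $S_{MM}\ne1$ by (14), for every $v\in\mathbb C^{M-1}$ there is a solution $u=\mathcal Uv$ in $\Omega_\infty$ with $u_M'(0)=0$, decaying closed channels, and
$$u_j=p_j^{-1/2}\big(v_je^{ip_jx}+(\hat Sv)_je^{-ip_jx}\big),\qquad j<M .$$
Channel $M$ carries no flux, so $\hat S$ is unitary.

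### B.1 A weighted bound in the quarter circle

For $0\le x\le1$ put
$$m=\int|u|^2dy,\qquad d=\int|u_x|^2dy,\qquad J=2\operatorname{Re}\int y\,u_y\bar u_x\,dy .$$
The multipliers $\bar u$ and $y\bar u_y$ give
$$m''=4d-2F(x),\qquad 2k^2m=F(x)+J'+y\,|\partial_nu|^2\big|_{\rm arc}.\tag{30}$$
By (15), $0\le F(x)\le F$.

The closed channels contribute positively to $m'(0)$, and channel $M$ contributes nothing. Since $p_j\ge\sqrt k$ for $j<M$, it follows that $m'(0)\ge-F/\sqrt k$. By (30), the function $m+Fx^2+Fx/\sqrt k$ is therefore nondecreasing.

Let $\epsilon=A/\sqrt k$, with a constant $A\ge1$ to be fixed, and put
$$Y=\int_0^1(x+\epsilon)\,m\,dx,\qquad Y'=\int_0^1\frac{d}{x+\epsilon}\,dx .$$
Comparing $[0,\epsilon]$ with $[\epsilon,2\epsilon]$ by this monotonicity gives
$$\sup_{[0,\epsilon]}m\le\epsilon^{-2}\int xm\,dx+6\epsilon^2F,\qquad Y\le3\int xm\,dx+6\epsilon^4F .\tag{31}$$

Integrate the first identity in (30) against $1/(x+\epsilon)$. Since $m(1)=m'(1)=0$,
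$$4Y'\le CF\log k-\frac{m'(0)}{\epsilon}+2\int\frac{m\,dx}{(x+\epsilon)^3}\le CF\log k+2A^{-4}k^2Y .$$

Next integrate the second identity in (30) against $x$. We have $\int|u_y|^2dy=d+k^2m-F(x)$, so $|J|\le2d+2k\sqrt{dm}$. Together with (15) this gives
$$2k^2\int xm\,dx\le\tfrac32F+4Y'+2k\sqrt{YY'} .$$
With (31) we obtain $k^2Y\le C(A^4F+Y')$, where $C$ is an absolute constant. For a large fixed $A$, the bound on $Y'$ can be inserted and its last term absorbed. Thus
$$k^2Y\le CF\log k,\qquad m(0)\le CF\,\frac{\log k}{k}.\tag{32}$$

By (16), $F\le4k|v|^2+p_M^2\,m(0)$. Since $p_M^2\le\sqrt M$, (32) shows that $F\le8k|v|^2$ for large $M$. In particular, $v=0$ forces $u=0$.

Split $u=u^\flat+u^\sharp$, where $u^\flat$ consists of the channels $j\le M$ in $x<0$. Put $\rho=|x|+k^{-1/2}$. The closed channels decay at rates at least $\sqrt k$, so (32) gives
$$\|\rho^{1/2}u^\sharp\|^2\le C\,\frac{\log k}{k}\,|v|^2,\qquad m(0)\le C|v|^2\log k .\tag{33}$$

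### B.2 The total mass of the scattering states

In this subsection $\sum_v$ runs over an orthonormal basis of $\mathbb C^{M-1}$. I claim that
$$\sum_v\Big(\|u^\sharp\|^2+\|u^\flat\|^2_{x>-a_2-1}\Big)\le C\log^3k .\tag{34}$$

For $u^\flat$, the channels $j<M$ contribute at most $C\sum_{j<M}1/p_j\le C$, by the unitarity of $\hat S$. Channel $M$ contributes $C\log k$, by (33) applied to the linear functional $v\mapsto u_M(0)$.

For $u^\sharp$, the part in $x<-1/2$ is exponentially small. Let $\zeta(x)$ be a cutoff equal to $1$ for $x\ge-1/2$ and to $0$ for $x\le-3/4$. Put $\mathcal R=(H_1-E-ik)^{-1}$, where $H_1$ is the Dirichlet Laplacian of $\Omega_1$. Then $\|\mathcal R\|\le1/k$, and the equation for $\zeta u$ gives
$$\|\zeta u\|\le k\|\mathcal R\zeta u^\sharp\|+\|\zeta u^\flat\|+k^{-1}\|2\zeta'u_x+\zeta''u\| .$$
The square of the last term is $O(|v|^2/k)$, so it contributes $O(1)$ to the sum of squares. By (33), the first term contributes at most
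$$Ck\log k\;\|\mathcal R\rho^{-1/2}\|_{HS}^2 .$$
It remains to show that this squared Hilbert–Schmidt norm is $O(k^{-1}\log^2k)$.

Let $(k_i^2,e_i)$ be the eigenpairs of $H_1$. At a point at distance $r$ from the boundary, for $n\ge1$,
$$\sum_{k_i\le n}|e_i|^2\le Cn^2,\qquad \sum_{|k_i-n|\le1}|e_i|^2\le\frac{Cn}{r+1/n}.$$
The first bound follows from domination by the free heat kernel, and it implies the second for $r<1/n$. For $r\ge1/n$, choose an even Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-1,1]$ and $\hat\phi$ supported in $[-1,1]$. By finite propagation speed, the diagonal kernel of
$$\phi\big(r(\sqrt{H_1}-n)\big)+\phi\big(r(\sqrt{H_1}+n)\big)$$
at that point equals its free value, which is $O(n/r)$.

Using the second bound for $n\le2k$ and the first beyond that range,
$$\sum_i\frac{|e_i|^2}{(k_i^2-E)^2+k^2}\le\frac{C}{k\,(r+1/k)} .$$
Integrate this against $\rho^{-1}$ over $\Omega_1$. For $|x|\le1/2$, the integrals over $y$ and over $x$ each give a factor $\log k$. Elsewhere $\rho^{-1}\le2$, and only one logarithm appears. This proves (34).

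### B.3 Counting level crossings

Put $\mathsf P=\operatorname{diag}(p_j)_{j<M}$ and $\Theta(a)=-e^{2i\mathsf Pa}\hat S$. The eigenfunctions of $H_a^0$ with eigenvalue $E$ are the restrictions of the solutions $\mathcal Uv$ with $\Theta(a)v=v$.

Rescaling the channels $j<M$ to unit length shows that the eigenvalues lie on analytic branches [19]. Differentiating the quadratic form gives their slopes:
$$\frac{dE}{da}=-\frac{\sum_{j<M}|u_j'(-a)|^2}{\|u\|^2}=-\frac{4\langle v,\mathsf Pv\rangle}{\|u\|^2}<0 .\tag{35}$$
At a degeneracy, the vectors $v$ of the different branches are orthogonal for the form $\langle\cdot,\mathsf P\cdot\rangle$.

For each length $a_*$ at which $E$ is an eigenvalue, put
$$\Pi_{a_*}=\sum\frac{vv^*}{\langle v,\mathsf Pv\rangle},$$
summed over the branches through $(a_*,E)$. The matrix function $(1+\Theta)(1-\Theta)^{-1}$ has nonnegative real part for $\operatorname{Im}a>0$. Since $\Theta'=2i\mathsf P\Theta$, its principal part at $a_*$ is $i\Pi_{a_*}/(a-a_*)$.

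At $a=s+i\eta$ with $\eta=k^{-1/2}$ we have $\|\Theta\|\le e^{-2}$. The Herglotz representation therefore gives
$$\sum_{a_*}\frac{\eta\,\Pi_{a_*}}{(s-a_*)^2+\eta^2}\le C,\qquad\text{and hence}\qquad \sum_{a_*\in I}\Pi_{a_*}\le C|I| .$$
Combining this matrix inequality with (34) and (35),
$$\sum_{\text{crossings of }E\text{ in }I}\Big|\frac{dE}{da}\Big|^{-1}\le C|I|\log^3k .$$
Integrate over $E\in W$ and change variables on each branch. The left side becomes the integral over $a\in I$ of the number of eigenvalues of $H_a^0$ in $W$. This proves Lemma 5. ∎
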